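# The optimal De Giorgi–Nash–Moser exponent at large ellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For divergence-form equations in dimension $n\ge3$ with symmetric measurable coefficients whose eigenvalues lie in $[1/K,K]$, we prove that the optimal Hölder exponent is
$$\mathsf C_n\,K^{n-2}e^{-\pi(n-2)K/4}\,\bigl(1+O(1/K)\bigr),$$
with $\mathsf C_n$ given by an explicit ODE. As an application, for coefficients with eigenvalues in $[1,\Lambda(X)]$, the condition $\int\exp\exp(c\sqrt\Lambda)<\infty$ forces continuity of solutions if and only if $c\ge\pi(n-2)/4$.

## 1. Introduction

Consider weak solutions $u\in W^{1,2}$ of
$$\operatorname{div}(A\nabla u)=0,\qquad A=A^T\text{ measurable},\qquad K^{-1}I\le A\le KI. \tag{1}$$
Let $\alpha(n,K)$ be the supremum of the $\alpha$ for which all such solutions are locally $C^{0,\alpha}$. It is positive by the theorem of De Giorgi and Nash.

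**Previous results.** In the plane $\alpha(2,K)=1/K$ (Morrey; Piccinini–Spagnolo [PS]). For $n\ge3$, the best bounds known to us are
$$e^{-C_nK}\le\alpha(n,K)\le e^{-c_nK}\qquad(K\text{ large}),$$
with unmatched constants. The lower bound follows from the Harnack inequality of Bombieri–Giusti [BG]. The upper bound is the main theorem of Guerra [G], who raises the question of the optimal constant in the exponent as $K\to\infty$. See [AAKT] for a recent account.

We improve both bounds until their ratio tends to $1$. Throughout, $n\ge 3$ and $m=n-2$. Let $Z$ solve
$$Z'=x^m+\sqrt{x^{2m}+Z^2},\qquad Z(0)=0.$$
Since $x^me^{-x}\le(e^{-x}Z)'\le2x^me^{-x}$, the limit $d_n=\lim_{x\to\infty}e^{-x}Z(x)$ exists and lies in $[m!,\,2\,m!]$. Put
$$\mathsf C_n=\frac{2m}{e\,d_n}\Bigl(\frac m2\Bigr)^m,\qquad \alpha_0(K)=\mathsf C_nK^me^{-\pi mK/4}.$$

**Theorem 1.** There are $C$ and $K_0$, depending only on $n$, such that the following hold for $K\ge K_0$.

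**(a)** With $\alpha=(1-C/K)\alpha_0(K)$, every bounded solution of (1) in $B_R$ satisfies
$$\operatorname{osc}_{B_r}u\le K^C(r/R)^\alpha\operatorname{osc}_{B_R}u,\qquad 0<r\le R.$$

**(b)** There is a $0$-homogeneous $A$ for which (1) has a nonconstant $\alpha$-homogeneous solution in $\mathbb R^n$ with $0<\alpha\le(1+C/K)\alpha_0(K)$.

Consequently
$$\boxed{\ \alpha(n,K)=\mathsf C_n\,K^{n-2}\,e^{-\pi(n-2)K/4}\,\bigl(1+O(1/K)\bigr).\ }$$

In particular, the optimal constant in Guerra's question is $\pi(n-2)/4$.

Our second result concerns De Giorgi's continuity problem for symmetric coefficients satisfying
$$I\le A(X)\le\Lambda(X)I,\qquad \int_{B_1}\exp\exp(c\sqrt\Lambda)\,dX<\infty. \tag{2}$$
As in [BS, G], weak solutions are taken in $H^1(B_1,A)$, the completion of $C^1$ under the norm $(\int A\nabla u\cdot\nabla u+\Lambda u^2)^{1/2}$. Continuity was known for sufficiently large $c$, by [AADKM] as explained in [G]. It was known to fail for sufficiently small $c$ [G, Theorem 1.2]. The best value was left open there.

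**Theorem 2.** If $c\ge\pi(n-2)/4$, every weak solution of $\operatorname{div}(A\nabla u)=0$ under (2) has a continuous representative. If $0<c<\pi(n-2)/4$, there are coefficients satisfying (2) and a bounded weak solution with no representative continuous at the origin.

The endpoint case of Theorem 2 uses the factor $K^{n-2}$ in Theorem 1. We do not determine $\alpha(n,K)$ exactly at finite $K$.

**Method and credit.** For Theorem 1(a) we follow the flux of $A\nabla u$ through $\{u>t\}\cap\partial B_r$ and build a nonlinear barrier functional from it. The use of level sets and isoperimetry is in the tradition of Talenti [T] and Friedland–Hayman [FH]. The main new ingredient is Proposition 5.

Our examples refine Guerra's mechanism of two weakly communicating polar caps. The slowly varying ansatz in §6.2 is modelled on his Theorem 1.2. Lemma 3(i) is the quasiharmonic-field viewpoint of Iwaniec–Sbordone [IS], and Lemma 3(ii) is a form of the inequality behind [PS].

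## 2. Preliminaries

Until §6, constants $C$ and implied constants depend only on $n$, and $K$ is large. Write $\kappa=(K+K^{-1})/2$, and let $\langle f\rangle_r$ be the average of $f$ over $B_r$.

We use the following local boundedness estimate, a special case of [BS, Theorem 1(i)]. If $I\le A\le\Lambda I$ with $\Lambda\in L^n$, and $u$ is a weak solution in $B_r$, then
$$\|u\|_{L^\infty(B_{r/2})}\le C\langle\Lambda^n\rangle_r^{C}\,\langle u^2\rangle_r^{1/2}. \tag{3}$$
For solutions of (1), applying this to $KA$ gives the constant $K^C$.

**Lemma 3.** (i) If $\mathbf g,\sigma\in\mathbb R^n$ satisfy $|\mathbf g|^2+|\sigma|^2\le2\kappa\,\sigma\cdot\mathbf g$, there is a symmetric $A$ with $K^{-1}I\le A\le KI$ and $A\mathbf g=\sigma$. It can be chosen as a Borel function of $(\mathbf g,\sigma,K)$.

(ii) Let $A$ be symmetric with $K^{-1}I\le A\le KI$. Let $|\omega|=1$ and $\mathbf g_T=\mathbf g-(\mathbf g\cdot\omega)\omega$. Then
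$$(A\mathbf g\cdot\omega)^2+|\mathbf g_T|^2\le K\,A\mathbf g\cdot\mathbf g.$$

*Proof.* (i) The hypothesis says $|\sigma-\kappa\mathbf g|\le\sqrt{\kappa^2-1}\,|\mathbf g|$. Hence $\sigma-\kappa\mathbf g=\tau\mathcal R\mathbf g$, where $0\le\tau\le\sqrt{\kappa^2-1}$ and $\mathcal R$ is a reflection or the identity. Take $A=\kappa I+\tau\mathcal R$, and note that $\kappa\pm\sqrt{\kappa^2-1}=K^{\pm1}$.

(ii) With $\tau=(A\mathbf g\cdot\omega)/(A\omega\cdot\omega)$,
$$A\mathbf g\cdot\mathbf g=\frac{(A\mathbf g\cdot\omega)^2}{A\omega\cdot\omega}+A(\mathbf g-\tau\omega)\cdot(\mathbf g-\tau\omega)\ge\frac{(A\mathbf g\cdot\omega)^2+|\mathbf g_T|^2}{K}.\qquad\square$$

Both halves of Theorem 1 use the same profile. For a large parameter $b$, set
$$L=\frac{\pi b}2,\qquad \ell=b^{1/3},\qquad x_1=L-\ell,\qquad S(x)=\sin^m(x/b)\quad(0\le x\le2L).$$
On $[x_1,L]$ we have $S=1+O(\ell^2/b^2)$, so
$$\int_{x_1}^LS^{\pm1}\,dx=\ell+O(1/b). \tag{4}$$
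Let $\zeta'=S+\sqrt{S^2+\zeta^2}$ with $\zeta(0)=0$. Put $Y=\zeta/S$ and $\rho=\sqrt{1+Y^2}$, so that $\zeta'=S(1+\rho)$.

**Lemma 4.** On $(0,L]$ we have $Y\le2(e^x-1)$ and $\rho\le2e^x$. Also
$$\zeta(x_1)=d_nb^{-m}e^{x_1}(1+O(1/b)).$$
Hence, if $b=mK/2+O(1/K)$, $\xi_1=2e^{-1-\ell}(1+O(1/b))$ and $a=\xi_1/\zeta(x_1)$, then
$$ma=\alpha_0(K)(1+O(1/K)),\qquad ae^{x_1}\le Cb^me^{-\ell}. \tag{5}$$

*Proof.* The first two bounds follow from $\zeta'\le\zeta+2S$, since $S$ increases on $[0,L]$.

The function $Z_b=b^m\zeta$ solves the equation for $Z$ with $x^m$ replaced by $b^mS$. Since $|x^m-b^mS|\le Cx^{m+2}b^{-2}$,
$$|(Z-Z_b)'|\le|Z-Z_b|+Cx^{m+2}b^{-2}.$$
Gronwall's inequality gives $e^{-x}|Z-Z_b|\le Cb^{-2}$. Moreover $|d_n-e^{-x_1}Z(x_1)|\le2\int_{x_1}^\infty x^me^{-x}dx=O(1/b)$. This proves the formula for $\zeta(x_1)$. Therefore $a=\frac2{e\,d_n}b^me^{-\pi b/2}(1+O(1/b))$, which gives (5). $\square$

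## 3. The example: proof of Theorem 1(b)

Let $\theta\in[0,\pi]$ be the polar angle. Set $\lambda=\kappa-1/\kappa$, $b=m\lambda$ and $x=b\theta$, so that $S=\sin^m\theta$. We construct Lipschitz functions $\phi(\theta)$ and $\Psi(\theta)$, respectively odd and even about $\pi/2$. Put $\beta=m+\alpha$ and
$$p=\alpha\phi,\qquad g=-\phi_\theta,\qquad q=\Psi_\theta/S,\qquad h=\beta\Psi/S,$$
$$u=r^\alpha\phi,\qquad \sigma=r^{\alpha-1}(q\,e_r-h\,e_\theta).$$
Then $\nabla u=r^{\alpha-1}(p\,e_r-g\,e_\theta)$ and
$$\operatorname{div}\sigma=r^{\alpha-2}\bigl(\beta q-(Sh)_\theta/S\bigr)=0.$$
The four functions $p,g,q,h$ will be bounded and $h$ will be continuous. Thus $u\in W^{1,2}_{\rm loc}$, and $\operatorname{div}\sigma=0$ in distributions, including across the axis and the origin. By Lemma 3(i), it suffices to arrange, for $0<\theta<\pi/2$,
$$p^2+g^2+q^2+h^2\le2\kappa(pq+gh). \tag{6}$$

For $x_1\le x\le L$, define $\phi\in[0,1)$ and $\Psi$ by
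$$\log\frac{1+\phi}{1-\phi}-\phi=\int_x^LS,\qquad \Psi=\frac{1-\phi^2}2.$$
Let $\phi_1$ and $\xi_1$ be their values at $x_1$. By (4), $\phi_1=1-O(e^{-\ell})$ and $\xi_1=2e^{-1-\ell}(1+O(1/b))$. Set
$$a=\xi_1/\zeta(x_1),\qquad \alpha=ma/\phi_1.$$
By (5), $\alpha=\alpha_0(K)(1+O(1/K))$. For $0\le x\le x_1$, define
$$\Psi=a\zeta(x),\qquad \phi=\phi_1+a\int_x^{x_1}Y.$$

**Verification of (6) for $x<x_1$.** Here
$$(p,g,q,h)=ma\,\bigl(\tau_1,\ \lambda Y,\ \lambda(1+\rho),\ \tau_2Y\bigr),\qquad \tau_1=\phi/\phi_1,\quad\tau_2=\beta/m.$$
By Lemma 4, $\tau_1,\tau_2\in[1,2]$. For large $K$ the function $D(\tau)=2\kappa\lambda\tau-2\lambda^2-\tau^2$ increases on $[1,2]$, and $D(1)=2\lambda/\kappa-1>0$. Since $(1+\rho)^2=2(1+\rho)+Y^2$, the right side of (6) minus the left side is at least
$$(ma)^2\bigl[(1+\rho)D(\tau_1)+Y^2D(\tau_2)\bigr]\ge0.$$

**Verification of (6) for $x_1<x<L$.** Here $g=2bS\Psi/(1+\phi^2)$ and $q=\phi g/S$. Therefore
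$$g^2+q^2\le\frac{(1+\phi^2)g^2}{S^2}=\frac{2b}\beta\,gh\le2\lambda\,gh.$$
Also $g/h\ge bS^2/\beta\ge\kappa/2$, so $h^2\le(2/\kappa)gh$. Finally $q\ge b\xi_1\phi\ge p\ge0$, so $p^2\le2\kappa pq$. Adding these three estimates gives (6). $\square$

## 4. A one-dimensional inequality

In §§4–5 we take
$$b=m\kappa,\qquad \xi_1=2e^{-1-\ell},\qquad a=\xi_1/\zeta(x_1),\qquad z=a\zeta.$$
Thus $z$ is an increasing bijection from $[0,x_1]$ to $[0,\xi_1]$, and
$$z'=aS(1+\rho),\qquad z'^2-z^2=2aSz'. \tag{7}$$
The function $\gamma=S'/S$ is decreasing on $(0,2L)$ and positive on $(0,L)$.

### 4.1 The weights

Let $v(x)=v_0\exp(-\int_0^xY/\rho)$. Define $W$ and $E$ on $[0,\xi_1]$ by
$$W(z)=\frac v\rho,\qquad E(z)=W(z)(z^2+z'^2)=2a^2S^2v(1+\rho),$$
choosing $v_0>0$ so that $E(\xi_1)=2$. For $\xi>\xi_1$, set
$$W(\xi)=\frac{w(\xi)}{\xi^2},\qquad w(\xi)=\max\{1-\xi,\tfrac12\},\qquad E(\xi)=2.$$
The function $W$ is positive, bounded and integrable. Put $G(\xi)=\int_0^\xi W$ and $G_\infty=G(\infty)$.

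Using $Y'=1+\rho-\gamma Y$ and $\rho'=YY'/\rho$, one computes
$$(vz)'=\frac{vz'}\rho,\qquad \bigl(S^2v(1+\rho)\bigr)'=\gamma S^2v\,\frac{(1+\rho)^2}\rho.$$
Hence, on $(0,x_1]$,
$$G(z)=vz=\rho\,zW(z),\qquad \frac d{dx}E(z)=2\gamma W(z)z'^2. \tag{8}$$
The normalization $E(\xi_1)=2$ gives $aG(\xi_1)=Y/(S(1+\rho))$, evaluated at $x_1$. Also $a(G_\infty-G(\xi_1))\le a/\xi_1=1/\zeta(x_1)$. By Lemma 4,
$$aG(\xi_1)=1+O(1/b),\qquad aG_\infty=1+O(1/b). \tag{9}$$

### 4.2 The inequality

**Proposition 5.** Let $Q:[t_-,t_+]\to[0,\infty)$ be absolutely continuous. Let $x:[t_-,t_+]\to[0,2L]$ be an increasing homeomorphism, locally absolutely continuous in the interior, with $x'>0$ a.e. Assume that $Q/\min(x,2L-x)^{m+1}$ is bounded. Writing $S=S(x(t))$, put
$$\mathcal I=\int_{t_-}^{t_+}W(Q)\left[\frac{Q'^2+S^2}{Sx'}-2Q\right]dt,\qquad \Omega=\{Q>\xi_1\}.$$
Then $\mathcal I\ge-8L$. If $|\Omega|\ge2$, then $\mathcal I\ge4-C/b$.

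*Proof.* **Step 1: splitting.** Since $z'\ge2aS$, the ratio $E(\xi)/\xi^{2m/(m+1)}$ is bounded for fixed $b$. Thus $E(Q)/S$ is bounded, and $\int E(Q)x'/S\,dt$ is finite. By the AM–GM inequality,
$$W(Q)\frac{Q'^2+S^2}{Sx'}+E(Q)\frac{x'}S\ge2\sqrt{W(Q)E(Q)}\,\sqrt{1+Q'^2/S^2}.$$
On $\Omega$, the right side is at least $2\sqrt{2W(Q)}\sqrt{1+Q'^2}$. Off $\Omega$, write $Q=z(\eta)$. By the definition of $E$ and Cauchy–Schwarz, the right side is then at least $2W(Q)\bigl(Q+z'(\eta)|Q'|/S\bigr)$. Hence $\mathcal I\ge\mathcal I_1+2\mathcal I_2$, where
$$\mathcal I_1=\int_{\{Q\le\xi_1\}}2W(Q)z'(\eta)\frac{|Q'|}S\,dt-\int_{t_-}^{t_+}E(Q)\frac{x'}S\,dt,$$
$$\mathcal I_2=\int_\Omega\Bigl(\sqrt{2W(Q)}\sqrt{1+Q'^2}-QW(Q)\Bigr)dt.$$
The integrand of $\mathcal I_2$ is nonnegative, because $w\le2$.

**Step 2: the term $\mathcal I_1$.** We use the isoperimetric property of symmetric intervals for the even log-convex density $1/S$ (compare [RCBM]), and prove the form we need.

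Let $M(x)=\int_x^LS^{-1}$. For fixed $\eta$, the function $x\mapsto1/S(x)-\gamma(\eta)M(x)$ has derivative $(\gamma(\eta)-\gamma(x))/S(x)$. Therefore
$$\frac1{S(x)}-\gamma(\eta)M(x)\ge\frac1{S(\eta)}-\gamma(\eta)M(\eta)\qquad(0<x<2L). \tag{10}$$

Define $\eta_*$ by $z(\eta_*)=\min(\xi_1,\max Q)$. For $0<\eta<\eta_*$, let $x_-<x_+$ be the values of $x(t)$ at the first and last $t$ with $Q(t)=z(\eta)$. Then
$$\int_{\{Q>z(\eta)\}}\frac{x'}S\,dt\le\int_{x_-}^{x_+}\frac{dx}S=M(x_-)+M(2L-x_+).$$
Apply the one-dimensional area formula to the first integral in $\mathcal I_1$. Apply the layer-cake formula and (8) to the second. This gives
$$\mathcal I_1\ge\int_0^{\eta_*}2W(z)z'^2\left[\frac1{S(x_-)}+\frac1{S(x_+)}-\gamma(\eta)\bigl(M(x_-)+M(2L-x_+)\bigr)\right]d\eta.$$
Now use (10) at $x_-$ and at $2L-x_+$:
$$\mathcal I_1\ge\int_0^{\eta_*}4W(z)z'^2\Bigl(\frac1S-\gamma M\Bigr)d\eta=\Bigl[4aG(z)-2E(z)M\Bigr]_{\eta=\eta_*}. \tag{11}$$
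The equality follows by differentiating the bracket, using (7) and (8). There is no boundary term at $0$, because $M\le L/S$ on $(0,L]$ and $E(z)/S\to0$.

Since $z'\ge z$, (8) gives $(\log E(z))'\ge\gamma$, so $E(z)/S$ increases on $(0,x_1]$. Thus $E(z)M\le2L/S(x_1)\le4L$. It follows that $\mathcal I\ge\mathcal I_1\ge-8L$.

If $\Omega\ne\emptyset$, then $\eta_*=x_1$, and (4), (9) and (11) give
$$\mathcal I_1\ge4-4\ell-C/b. \tag{12}$$

**Step 3: the term $\mathcal I_2$.** It remains to show that $\mathcal I_2\ge2\ell$ when $|\Omega|\ge2$. For $|T|\le1$ and $\xi>0$, define
$$\Phi(T,\xi)=\int_0^T\Bigl(1+\log\frac{1-\tau^2}{2\xi}\Bigr)d\tau.$$
Then $\Phi(\pm1,\xi_1)=\pm(\log(2/\xi_1)-1)=\pm\ell$. We claim that
$$\bigl(\xi W(\xi)+\Phi_T\bigr)_+^2+\Phi_\xi^2\le2W(\xi)\qquad(|T|<1,\ \xi>\xi_1). \tag{13}$$
With $P=(1-T^2)/2\in(0,\frac12]$, this reads
$$\bigl(w+\xi+\xi\log(P/\xi)\bigr)_+^2\le2w-1+2P.$$
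For $\xi\ge\frac12$, the left side is nonincreasing in $\xi$ and the right side is constant. So we may assume $\xi\le\frac12$. With $y=\log(P/\xi)$, the claim becomes
$$(1+\xi y)_+^2\le1-2\xi+2\xi e^y.$$
This is trivial if $\xi y\le-1$. Otherwise it is equivalent to $\xi y^2\le2(e^y-1-y)$, which is clear for $y\ge0$. For $y<0$ we have $e^y\ge\frac{2+y}{2-y}$ and $\xi(2-y)\le2$, so
$$2(e^y-1-y)\ge\frac{2y^2}{2-y}\ge\xi y^2.$$
This proves (13).

Now put
$$\mu(t)=|\Omega\cap(t_-,t)|,\qquad T(t)=-(1-\mu)_++(\mu+1-|\Omega|)_+,\qquad \bar Q=\max(Q,\xi_1).$$
Since $|\Omega|\ge2$, the function $T$ is Lipschitz and nondecreasing, from $-1$ to $1$. The function $\Phi(T,\bar Q)$ is absolutely continuous, and its total increment is $2\ell$.

Its derivative vanishes a.e. off $\Omega$. At a.e. point of $\Omega$ there are two possibilities. If $T=T'=0$, the derivative again vanishes. Otherwise $T'=1$, and (13) with Cauchy–Schwarz gives
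$$\Phi_T+\Phi_\xi Q'\le\sqrt{2W(Q)}\sqrt{1+Q'^2}-QW(Q).$$
Integrating, we get $\mathcal I_2\ge2\ell$. Together with (12), this yields $\mathcal I\ge4-C/b$. $\square$

## 5. Regularity: proof of Theorem 1(a)

Set $\alpha=ma(1-C_1/b)$ and $\beta=m+\alpha$, where $C_1=C_1(n)$ is chosen below. By (5), it suffices to prove the estimate with this $\alpha$.

**Step 0: reduction to analytic coefficients.** By scaling, take $R=1$. Extend $A$ by $I$ and convolve with Gaussians. This gives real-analytic $A_j\to A$ a.e., with the same ellipticity bounds. Let $u_j\in u+W_0^{1,2}(B_1)$ be the corresponding solutions. They are analytic in $B_1$, and
$$\operatorname{osc}u_j\le\operatorname{osc}u,\qquad \|\nabla(u_j-u)\|_2\le K\|(A_j-A)\nabla u\|_2\to0.$$
An estimate for $u_j$ on $B_{1/2}$ therefore passes to the limit.

So we may assume that $A$ and $u$ are analytic near $\overline B_1$ and that $\operatorname{osc}_{B_1}u=2$. By the maximum principle and analyticity, $u$ is nonconstant on each $\partial B_r$. Hence the critical set and each level set of $u|_{\partial B_r}$ have zero surface measure.

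**Step 1: the flux function.** Divide all volume and surface integrals by $|\mathbb S^{n-2}|$. A cap of angle $\theta$ in $\partial B_1$ then has measure $\int_0^\theta\sin^m$ and perimeter $\sin^m\theta$. Let $\nabla_T$ be the tangential gradient on spheres, and define
$$F(t,r)=\int_{\partial B_r\cap\{u>t\}}A\nabla u\cdot e_r,\qquad \mathcal E(t,r)=\int_{\partial B_r\cap\{u=t\}}\frac{A\nabla u\cdot\nabla u}{|\nabla_Tu|}.$$
The second quantity is defined at regular values $t$. The function $F$ is continuous. It vanishes for $t$ outside the range of $u|_{\partial B_r}$, because the total flux is zero.

Test the equation in $B_r$ with a primitive of $f$ composed with $u$, and then use the coarea formula on spheres. This gives
$$\int f(t)F(t,r)\,dt=\int_{B_r}f(u)\,A\nabla u\cdot\nabla u=\int_0^r\!\!\int f(t)\,\mathcal E(t,r')\,dt\,dr' \tag{14}$$
for continuous $f$, and hence for bounded Borel $f$. So $F\ge0$. Using rational $r$ and continuity, we also get that for a.e. $t$,
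$$F(t,r)=\int_0^r\mathcal E(t,r')\,dr'\quad\text{for all }r.$$

Let $u_r(X)=r^{-\alpha}u(rX)$, which solves (1) with coefficients $A(rX)$. Its corresponding quantities on the unit sphere are
$$Q_r(t)=r^{-\beta}F(r^\alpha t,r),\qquad \mathcal E_r(t)=r^{1-\beta}\mathcal E(r^\alpha t,r).$$
Define
$$N(r)=\int G(Q_r(t))\,dt=r^{-\alpha}\int G\bigl(r^{-\beta}F(t,r)\bigr)\,dt.$$
Since $G$ is Lipschitz and $\mathcal E$ is integrable, $N$ is locally absolutely continuous on $(0,1]$. For a.e. $r$,
$$rN'(r)=-\alpha N+\int W(Q_r)\,(\mathcal E_r-\beta Q_r)\,dt. \tag{15}$$

**Step 2: isoperimetry on the sphere.** Fix $r$ and write $Q=Q_r$. Let $[t_-,t_+]$ be the range of $u_r$ on $\partial B_1$. Let $V(t)$ be the measure of $\{u_r<t\}\cap\partial B_1$, and define $\theta(t)$ by $V(t)=\int_0^{\theta(t)}\sin^m$.

On $\partial B_1$, write $g=|\nabla_Tu_r|$, $q=A(r\,\cdot)\nabla u_r\cdot e_r$ and $\Gamma_t=\{u_r=t\}$. Since the critical set is null, the coarea formula shows that $V$ and $Q$ are absolutely continuous, with
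$$V'=\int_{\Gamma_t}\frac1g>0,\qquad Q'=-\int_{\Gamma_t}\frac qg\qquad\text{for a.e. }t\in(t_-,t_+).$$
Lemma 3(ii), Cauchy–Schwarz and the spherical isoperimetric inequality give
$$K\mathcal E_rV'\ge\int_{\Gamma_t}\Bigl(\frac{q^2}g+g\Bigr)\int_{\Gamma_t}\frac1g\ \ge\ Q'^2+|\Gamma_t|^2\ \ge\ Q'^2+\sin^{2m}\theta.$$

Put $x=b\theta$, so that $V'=Sx'/b$. Since $q$ is bounded and has mean zero, $Q/\min(x,2L-x)^{m+1}$ is bounded. Thus Proposition 5 applies. Moreover $2b/K-\beta=mK^{-2}-\alpha\ge\frac12K^{-2}$. So (15) yields
$$rN'(r)\ge\frac bK\,\mathcal I-\alpha N+\frac1{2K^2}\int QW(Q)\,dt. \tag{16}$$

**Step 3: a barrier.** We claim that $N'(r)>0$ for a.e. $r$ such that
$$(2+1/b)G_\infty\le N(r)\le(2+2/b)G_\infty. \tag{17}$$
By (9), for such $r$ we have $\alpha N\le2m(1-C_1/b)(1+C/b)$, with $C$ independent of $C_1$. Let $\Omega=\{Q>\xi_1\}$.

Suppose first that $|\Omega|\ge2$. Since $b/K\ge m/2$, Proposition 5 and (16) give
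$$rN'\ge2m(1-C/b)-2m(1-C_1/b)(1+C/b).$$
This is positive once $C_1$ is fixed large enough.

Suppose instead that $|\Omega|<2$. Then (17) forces $\int_{\{Q\le\xi_1\}}G(Q)\,dt\ge G_\infty/b$. By (8) and Lemma 4, $G(\xi)\le2e^{x_1}\xi W(\xi)$ for $\xi\le\xi_1$. Using (5) and (9),
$$\int QW(Q)\,dt\ge\frac{G_\infty}{2be^{x_1}}\ge\frac{e^\ell}{Cb^{m+1}}.$$
Since $\mathcal I\ge-8L$, (16) gives $rN'\ge-Cb+e^\ell/(Cb^{m+3})$. This is positive for large $K$, because $\ell=b^{1/3}$. The claim follows.

Now $N(1)\le G_\infty\operatorname{osc}_{B_1}u=2G_\infty$. By the claim, $N$ cannot cross the interval (17) downwards as $r$ increases. Therefore
$$N(r)\le3G_\infty\qquad(0<r\le1). \tag{18}$$

**Step 4: from flux to oscillation.** By (9) and (18), $|\{Q_r>\xi_1\}|\le3G_\infty/G(\xi_1)\le4$. Let $f(t)=\int_0^t\mathbf 1_{\{Q_r\le\xi_1\}}$, so that $|f(t)-t|\le4$. Applying (14) to $u_r$,
$$\int_{B_1}|\nabla (f\circ u_r)|^2\le K\int_{\{Q_r\le\xi_1\}}Q_r\,dt\le K\operatorname{osc}_{B_1}u_r.$$
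By Poincaré's inequality, $u_r$ lies within $C\bigl(1+(K\operatorname{osc}_{B_1}u_r)^{1/2}\bigr)$ of a constant in $L^2(B_1)$. By (3), the numbers $o_j=\operatorname{osc}_{B_1}u_{2^{-j}}$ therefore satisfy
$$o_{j+1}\le K^C(1+\sqrt{o_j}),\qquad o_0=2.$$
By induction $o_j\le4K^{2C}$, that is, $\operatorname{osc}_{B_{2^{-j}}}u\le4K^{2C}2^{-j\alpha}$. This proves Theorem 1(a). $\square$

## 6. Proof of Theorem 2

### 6.1 Continuity for $c\ge\pi m/4$

It suffices to take $c=\pi m/4$. By (3), $u$ is locally bounded. Fix an interior point, translate it to $0$, and normalize so that $|u|\le1$ nearby. We show that the essential oscillation of $u$ on $B_r$ tends to $0$ with $r$. As the point is arbitrary, this gives a continuous representative. Constants may now depend on the integral in (2).

For a large integer $J$, put $R=2^{-J}$ and define $K$ by
$$e^{cK}=(2n+1)J.$$
Let $D=\{\Lambda>K^2\}$. Set $\tilde A=A$ off $D$ and $\tilde A=I$ on $D$. Let $\tilde u\in u+W_0^{1,2}(B_R)$ solve $\operatorname{div}(\tilde A\nabla\tilde u)=0$, so that $|\tilde u|\le1$. Theorem 1(a) applies to $\tilde A/K$, with $\alpha\ge K^m/(CJ)$. Hence
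$$\operatorname{osc}_{B_{R^2}}\tilde u\le K^C2^{-J\alpha}\le K^Ce^{-K^m/C}. \tag{19}$$
The difference $U=u-\tilde u$ solves $\operatorname{div}(\tilde A\nabla U)=\operatorname{div}f$, where $f=(\tilde A-A)\nabla u$. We show that $U$ is negligible on $B_{R^2}$.

**An $L^p$ estimate.** We recall Meyers' argument [M]. Let $\Pi\mathbf f=\nabla\varphi$, where $\varphi\in W^{1,p}_0(B_R)$ and $\Delta\varphi=\operatorname{div}\mathbf f$. By Calderón–Zygmund theory, $\Pi$ is bounded on $L^p$ for $1<p<\infty$, uniformly in $R$. Its norm on $L^2$ is $1$. By Riesz–Thorin, $\|\Pi\|_p\le1+\frac12K^{-2}$ for $p=2-\delta_nK^{-2}$, with $\delta_n>0$ small.

The equation $\operatorname{div}(\tilde A\nabla\varphi)=\operatorname{div}\mathbf f$ is equivalent to
$$\nabla\varphi=\Pi\bigl[(I-K^{-2}\tilde A)\nabla\varphi+K^{-2}\mathbf f\bigr].$$
The right side is a contraction on $L^p$ with constant at most $1-\frac12K^{-2}$. So there is a unique solution $\varphi\in W_0^{1,p}(B_R)$, and
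$$\|\nabla\varphi\|_p\le3\|\mathbf f\|_p. \tag{20}$$

**Smallness of $f$.** Put $\nu=2p/(2-p)\le CK^2$. For $2\le k\le\nu$ and large $J$, the function $y^k\exp(-e^{cy})$ decreases on $[K,\infty)$. Hence (2) gives, for $R^2\le r\le2R$,
$$\langle\mathbf 1_D\Lambda^{k/2}\rangle_r\le C\,4^{nJ}K^ke^{-(2n+1)J}\le CK^ke^{-J}. \tag{21}$$
In particular $\langle\Lambda^n\rangle_r\le CK^{2n}$. Caccioppoli's inequality then gives $r^2\langle A\nabla u\cdot\nabla u\rangle_r\le CK^2$ for $R^2\le r\le R$.

Since $|f|\le\mathbf 1_D\sqrt\Lambda\,(A\nabla u\cdot\nabla u)^{1/2}$, Hölder's inequality and (21) yield
$$r\langle|f|^p\rangle_r^{1/p}\le\varepsilon:=CK^2e^{-J/\nu}\qquad(R^2\le r\le R). \tag{22}$$
As $K=O(\log J)$, the number $\varepsilon$ decays faster than any power of $J$.

**Summing over scales.** Let $r_j=2^{-j}$ and write $f=\sum_{j=J}^{2J}f_j$ on $B_R$. Here $f_j$ is the restriction of $f$ to $B_{r_j}\setminus B_{r_{j+1}}$ for $j<2J$, and $f_{2J}$ is its restriction to $B_{R^2}$. Let $U_j$ be the corresponding solutions, so that $U=\sum U_j$ by uniqueness.

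By (20), (22) and the Sobolev inequality with exponent $np/(n-p)\ge2$,
$$\langle U_j^2\rangle_{r_j}^{1/2}\le C\varepsilon.$$
For $j\le2J-2$, the function $U_j$ solves the homogeneous equation in $B_{r_{j+1}}$, so (3) gives $|U_j|\le K^C\varepsilon$ on $B_{R^2}$. To justify (3) here, first truncate $f_j$, so that the solution lies in $W^{1,2}$, and then pass to the limit using (20). For the last two indices, the displayed bound applies directly. Thus $\langle U^2\rangle_{R^2}^{1/2}\le JK^C\varepsilon$.

Combine this with (19), and apply (3) to $u-\tilde u(0)$ in $B_{R^2}$. Since $m\ge1$,
$$\operatorname*{ess\,osc}_{B_{R^2/2}}u\le K^C\bigl(e^{-K^m/C}+J\varepsilon\bigr)\longrightarrow0\qquad(J\to\infty).\qquad\square$$

### 6.2 A discontinuous solution for $c<\pi m/4$

Choose $b_0$ with $2/\pi<b_0<m/(2c)$. Then choose $\delta,\eta>0$ with $b_0(\pi/2-\delta)>1+\eta$. Constants may depend on these choices. For $s=\log(1/r)$ large, put
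$$K=c^{-1}\log s,\qquad b=b_0\log s,\qquad \varepsilon=\eta s^{-1-\eta},\qquad H=e^{-b(\pi/2-\theta)}.$$
For $0\le\theta\le\pi/2$, define
$$u=(1+s^{-\eta})(1-H),\qquad \psi=\min(\theta/\delta,1)\,H+\varepsilon\theta.$$
Extend $u$ oddly and $\psi$ evenly about $\theta=\pi/2$. Set
$$p=-u_s,\qquad g=-u_\theta,\qquad q=\psi_\theta+m\psi\cot\theta,\qquad h=m\psi-K^{-1}(K\psi)_s,$$
and $\sigma=r^{-1}(q\,e_r-h\,e_\theta)$. Then $\nabla u=r^{-1}(p\,e_r-g\,e_\theta)$, and
$$r^2\operatorname{div}(K\sigma)=mKq-(Kq)_s-(\partial_\theta+m\cot\theta)(Kh)=0.$$

We verify (6) with $\kappa=\kappa(s)$. By symmetry it suffices to take $\theta<\pi/2$. Uniformly in $\theta$, as $s\to\infty$,
$$p=\varepsilon+O(H/s),\qquad g=(1+o(1))bH,\qquad h=(m+o(1))\psi,\qquad \varepsilon\le q\le C\varepsilon+(b+C)H.$$

For $\theta\le\delta$ we have $bH=o(\varepsilon)$. So all four quantities are $O(\varepsilon)$, while $pq+gh\ge\varepsilon^2/2$. Since $\kappa\to\infty$, (6) holds for large $s$.

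For $\theta>\delta$ we have
$$pq+gh\ge(1-o(1))(\varepsilon^2+mbH^2),$$
$$p^2+g^2+q^2+h^2\le C\sqrt b\,\varepsilon^2+(2+o(1))b^2H^2.$$
Since $2\kappa\ge K$ and $mK/b=m/(cb_0)>2$, (6) again holds for large $s$.

Apply Lemma 3(i) and multiply the resulting matrix by $K$. In a small ball $B_{r_0}$ we obtain a symmetric measurable $A$ with
$$A\nabla u=K\sigma,\qquad I\le A\le\Lambda I,\qquad \Lambda=K^2.$$
The function $\exp\exp(c\sqrt\Lambda)=1/r$ is integrable.

The function $h$ is continuous, and $|\nabla u|+|K\sigma|\le C(\log s)^2/r$. Since $n\ge3$, it follows that $u\in W^{1,5/2}(B_{r_0})$ and that $K\sigma$ is divergence free in distributions on $B_{r_0}$. As $\Lambda\in L^5$, smooth approximation in $W^{1,5/2}$ shows that $u\in H^1(B_{r_0},A)$. So $u$ is a bounded weak solution.

Finally, as $r\to0$, we have $u\to1$ uniformly on $\{\theta\le\pi/4\}$ and $u\to-1$ uniformly on $\{\theta\ge3\pi/4\}$. No representative of $u$ is continuous at $0$. A dilation transfers the example to $B_1$. $\square$
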